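\documentclass[leqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[mathscr]{euscript}
\usepackage[linktocpage]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\teich}{\mathscr{T}}
\newcommand{\cubic}{\mathscr{Q}}
\newcommand{\dproj}{\mathscr{P}}
\newcommand{\mbar}{\overline{\mathscr{M}}}
\newcommand{\map}{\mathsf{Map}^{+}(S)}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\hor}{\mathsf{hor}}
\newcommand{\tr}{\operatorname{\mathsf{tr}}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\rea}{\mathbb{R}}
\newcommand{\zb}{\bar{z}}
\newcommand{\sbar}{\bar{s}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\N}{\mathsf{N}}

\begin{document}
\title{Volumes of moduli spaces of convex projective surfaces of bounded area}
\author{Claude}
\date{Autonomous unpublished manuscript}

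\begin{abstract}
A convex flat real projective structure on a compact oriented surface of genus $g\geq 2$ underlies an Einstein AH structure, whose distinguished metric, the Blaschke metric, has area at least $4\pi(g-1)$. The moduli space of these structures has infinite volume with respect to the Goldman symplectic form. Here it is shown that the part of it on which the area is at most $4\pi(g-1)+L$ has volume equal to a polynomial in $L$ of degree $8g-8$. The coefficients are given explicitly, in every genus, as intersection numbers on the moduli space of stable curves. The lowest is a multiple of the Weil-Petersson volume, and the highest is a multiple of the top Segre number of the bundle of cubic differentials. The proof rests on a bound for the Goldman form, deduced from the vortex equation, that is uniform as the conformal structure degenerates.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
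\tableofcontents

\section{Introduction}
By work of S. Wolpert, \cite{Wolpert-line,Wolpert-chern}, the Weil-Petersson volume of the moduli space of compact hyperbolic surfaces is an intersection number on the moduli space $\mbar_{g}$ of stable curves. M. Mirzakhani, \cite{Mirzakhani}, showed that for surfaces with geodesic boundary the volume is a polynomial in the boundary lengths, again with intersection numbers as coefficients. In the present paper a result of this kind is proved for convex flat real projective structures. The starting point is their description by D.~J.~F. Fox, \cite{Fox}, as Einstein AH structures, that is, as solutions of a vortex equation coupling a metric to a cubic holomorphic differential.

\subsection{}
Let $S$ be a compact oriented surface of genus $g\geq 2$, and let $\map$ be its mapping class group. The deformation space $\dproj$ of convex flat real projective structures on $S$ is a cell of dimension $16g-16$, identified by the holonomy with the Hitchin component for $SL(3,\rea)$; see \cite{Goldman-convex,Choi-Goldman,Hitchin}. It carries the $\map$-invariant \textbf{Goldman form} of \cite{Goldman-symplectic},
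\begin{align}\label{goldman}
\Omega(a,a')=\int_{S}\tr(a\wedge a'),
\end{align}
in which $a$ and $a'$ are one-forms representing variations of the flat $SL(3,\rea)$ connection. The \textbf{Goldman volume} of an invariant subset of $\dproj$ means the integral of $|\Omega^{8g-8}|/(8g-8)!$ over its quotient by $\map$, taken in the orbifold sense (see section \ref{boundarysection}).

The problem of extending Mirzakhani's theory to Hitchin components goes back to F. Labourie and G. McShane, \cite{Labourie-McShane}, who generalized the identities on which her recursion is based. An immediate difficulty is that the total volume is infinite; see S. Choi and H. Jung, \cite{Choi-Jung}. For $SL(3,\rea)$, Z. Sun, \cite{Sun}, proposed imposing a bound on an invariant such as the area. He showed that the resulting volumes are finite and gave polynomial upper bounds. To the author's knowledge no such volume has previously been evaluated.

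\subsection{}
A point of $\dproj$ determines on $S$ its \textbf{Blaschke metric}, normalized so that for a hyperbolic structure it is the metric of Gaussian curvature $-1$. Its area is at least $4\pi(g-1)$, with equality exactly for the hyperbolic structures. For $L\geq 0$, let $V_{g}(L)$ be the Goldman volume of the set on which this area is at most $4\pi(g-1)+L$. Let $\kappa_{j}$ and $\lambda_{j}$ be the Mumford and Hodge classes on $\mbar_{g}$, and define classes $s_{k}$ of complex degree $k$ by
\begin{align}\label{segre}
\sum_{k\geq 0}s_{k}=(1+\lambda_{1}+\dots+\lambda_{g})\exp\Big(\sum_{j\geq 1}\frac{1+2^{j}}{j}\kappa_{j}\Big).
\end{align}

\begin{theorem}\label{maintheorem}
For every $g\geq 2$ and $L\geq 0$ there holds
\begin{align}\label{mainformula}
V_{g}(L)=\sum_{k=0}^{3g-3}\frac{(2\pi L)^{5g-5+k}}{(5g-5+k)!}\,\frac{(4\pi^{2})^{3g-3-k}}{(3g-3-k)!}\int_{\mbar_{g}}s_{k}\,\kappa_{1}^{3g-3-k}.
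\end{align}
Each of the integrals is a positive rational number. In particular, $V_{g}$ is a polynomial of degree $8g-8$.
\end{theorem}

The proof is completed in section \ref{segresection}. For example,
\begin{align}\label{genustwo}
V_{2}(L)=\frac{86\,\pi^{11}}{2025}L^{5}+\frac{74\,\pi^{10}}{2025}L^{6}+\frac{142\,\pi^{9}}{14175}L^{7}+\frac{67\,\pi^{8}}{75600}L^{8}.
\end{align}
The $k=0$ term of \eqref{mainformula} is $2^{3g-3}(2\pi L)^{5g-5}/(5g-5)!$ times the Weil-Petersson volume. The leading coefficient is a multiple of the top Segre number of the bundle of cubic differentials. For quadratic differentials, the corresponding number was shown by D. Chen, M. M\"oller, and A. Sauvaget, \cite{Chen-Moller-Sauvaget}, to give the Masur-Veech volume of the principal stratum.

Theorem \ref{maintheorem} also determines the order of growth of the volume when the Hilbert area is used instead.

\begin{corollary}\label{hilbertcorollary}
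For each $g\geq 2$ there is $C>0$ such that, for all $A\geq C$, the Goldman volume of the set of structures having Hilbert area at most $A$ lies between $C^{-1}A^{8g-8}$ and $CA^{8g-8}$.
\end{corollary}

\subsection{}
By a theorem of F. Labourie, \cite{Labourie}, and J. Loftin, \cite{Loftin}, building on work of C.~P. Wang, \cite{Wang}, $\dproj$ is the bundle of cubic holomorphic differentials over Teichm\"uller space. Three features of the treatment of this correspondence in sections $7$--$9$ of \cite{Fox} are used here. The area exceeds $4\pi(g-1)$ by a multiple of the squared norm of the cubic torsion. Multiplying the cubic differential by a unit complex number leaves the metric unchanged. Finally, the maximum principle bounds the metric in terms of the hyperbolic metric and the differential.

The circle action just mentioned is Hamiltonian, with the area as its moment map and Teichm\"uller space as its fixed set. Formula \eqref{mainformula} is what the theorem of J.~J. Duistermaat and G.~J. Heckman, \cite{Duistermaat-Heckman}, would give were the moduli space of curves compact. It is not, and the main point is to show that nothing is contributed at infinity. This does not follow from linearizing along the fixed set, because a bound on the area does not keep the Blaschke metric within a bounded factor of the hyperbolic metric when a curve is pinched. The estimate that replaces the linearization is Theorem \ref{horizontaltheorem}.

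\subsection{}
Section \ref{notationsection} fixes conventions and collects the facts needed about $\mbar_{g}$. Section \ref{vortexsection} contains estimates for the vortex equation. In section \ref{potentialsection} there is found a potential for the Goldman form, and in section \ref{horizontalsection} its complex Hessian is estimated.

That the Goldman form is compatible with the complex structure of the bundle of cubic differentials is known from work of C. El Emam and N. Sagman, \cite{ElEmam-Sagman}, and of B. Collier, J. Toulisse, and R. Wentworth, \cite{Collier-Toulisse-Wentworth}. Earlier, N. Rungi and A. Tamburelli, \cite{Rungi-Tamburelli}, had constructed a semi-pseudo-K\"ahler structure for which the circle action is Hamiltonian. What is needed of these results is proved directly, because the exact constants matter. The computation in section \ref{horizontalsection} follows the method of B. Berndtsson, \cite{Berndtsson}. At first order along the zero section it gives the positivity of the $L^{2}$ metric on cubic differentials, which was used in this setting by I. Kim and G. Zhang, \cite{Kim-Zhang}.

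In section \ref{reductionsection} the volume is expressed in terms of the Chern forms of that $L^{2}$ metric. In section \ref{segresection} their integrals are identified with intersection numbers.

\section{Notation and terminology}\label{notationsection}
In this section there are fixed the conventions used in what follows. Throughout, $n=3g-3$ and $r=5g-5$.

\subsection{}
The normalization $dd^{c}=\tfrac{i}{2\pi}\partial\bar{\partial}$ is used. On a Riemann surface with local coordinate $z$, tensors are denoted by their coefficients, subscripts denote partial derivatives, and $\int f$ means $\int_{S}f\,\tfrac{i}{2\pi}dz\wedge d\zb$. If $\alpha$ is a real $(1,1)$-form and $v$ is the derivative $\partial_{s}$ of a holomorphic disk, the number $\alpha[v]$ is defined by writing the pullback of $\alpha$ as $\alpha[v]\tfrac{i}{2\pi}ds\wedge d\sbar$. Forms on the base of a fibration are not distinguished from their pullbacks. Integration over the fibers of a family of curves is written $\pi_{\ast}$. For a vector bundle $E$, $\proj(E)$ is the bundle of lines in $E$.

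\subsection{}
Let $Y\to Z$ be a holomorphic submersion with fibers of dimension $d$, and let $\alpha$ be a real $(1,1)$-form on $Y$ that is positive definite on the fibers. The \textbf{horizontal part} of $\alpha$ at $y\in Y$ is the $(1,1)$-form on the tangent space of $Z$ given by
\begin{align*}
\alpha^{\hor}[v]=\min\{\alpha[w]:w\in T^{1,0}_{y}Y\text{ is a lift of }v\}.
\end{align*}
The minimum is attained by the lift that is $\alpha$-orthogonal to the fiber. Adding to $\alpha$ a form pulled back from $Z$ adds that form to $\alpha^{\hor}$. If $\gamma$ is a form on $Z$ of bidegree $(\dim Z-k,\dim Z-k)$, the orthogonal splitting yields
\begin{align}\label{splitting}
\alpha^{d+k}\wedge\gamma=\tbinom{d+k}{k}\,\alpha^{d}\wedge(\alpha^{\hor})^{k}\wedge\gamma.
\end{align}

\subsection{}
Let $\teich$ be the Teichm\"uller space of $S$, and let $\cubic\to\teich$ be the holomorphic vector bundle, of rank $r$, of cubic holomorphic differentials. The hyperbolic metric of a point of $\teich$ is written $2e^{\phi_{0}}|dz|^{2}$. Thus $(\phi_{0})_{z\zb}=e^{\phi_{0}}$ and $\int e^{\phi_{0}}=2g-2$. The minimum of $1$ and its systole is denoted by $\ell$. The \textbf{$L^{2}$ metric} on $\cubic$ is $\|q\|^{2}=\int|q|^{2}e^{-2\phi_{0}}$.

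A vector $v\in T^{1,0}\teich$ is represented by a unique \textbf{harmonic} Beltrami differential $\mu$. This is characterized by $\mu_{z}+(\phi_{0})_{z}\mu=0$ or, equivalently, by minimizing $\int|\mu|^{2}e^{\phi_{0}}$ in its class. Write $\|v\|_{\infty}=\max|\mu|$. By \cite{Wolpert-chern}, the form $\omega_{0}=\tfrac{1}{2}\pi_{\ast}(dd^{c}\phi_{0})^{2}$ is a multiple of the Weil-Petersson form, and
\begin{align}\label{wp}
\omega_{0}[v]=\int|\mu|^{2}e^{\phi_{0}}\leq(2g-2)\|v\|_{\infty}^{2}.
\end{align}
(This is also the case $q\equiv0$ of Lemma \ref{levilemma}.) In the normalization of \cite{Mirzakhani} the Weil-Petersson form is $4\pi^{2}\omega_{0}$.

\subsection{}\label{boundarysection}
By \cite{Looijenga,Boggi-Pikaart} there is a torsion-free subgroup $\Gamma\subset\map$ of finite index such that $B=\teich/\Gamma$ has a smooth projective compactification $\bar{B}$ over which the universal curve extends to a family of stable curves. After blowing up, $D=\bar{B}\setminus B$ can be supposed to be a simple normal crossing divisor. Orbifold volumes, and integrals over $\mbar_{g}$, are computed on this cover and divided by the index of $\Gamma$. The bundle $E=\cubic/\Gamma$ extends to $\bar{B}$ as the direct image $\bar{E}$ of the third power of the relative dualizing sheaf.

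Let $\sigma$ be the canonical section of $\mathscr{O}(D)$, normed so that $|\sigma|^{2}\leq e^{-e}$, and put $\varrho=\log(-\log|\sigma|^{2})\geq1$. Let $\omega_{P}$ be a K\"ahler form on $B$ of \textbf{Poincar\'e type}, meaning that near each point of $D$ it is comparable with the Poincar\'e metric of a product of disks and punctured disks. The following facts will be used. In them $C$ denotes a positive constant.

\begin{enumerate}
\item\label{b1} \textit{The forms $d\varrho$ and $dd^{c}\varrho$ are bounded with respect to $\omega_{P}$, and $\int_{B}\varrho^{2}\omega_{P}^{n}<\infty$.} This is a computation in local coordinates.

\item\label{b2} \textit{There holds $\|v\|_{\infty}^{2}\leq C\omega_{P}[v]$.} Indeed, a vector of $\omega_{P}$-length one is the derivative at the center of a holomorphic disk in $B$ of radius bounded below. Lift the disk to $\teich$ and compose with the Bers embedding based at its center. By Nehari's bound the result is uniformly bounded in the hyperbolic supremum norm. Its derivative at the center has norm a fixed multiple of $\|v\|_{\infty}$, and the Cauchy estimate applies.

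\item\label{b3} \textit{There holds $|\log\ell|\leq C\varrho$. For any smooth metric $\|\cdot\|_{1}$ on $\bar{E}$ there holds}
\begin{align*}
C^{-1}\|q\|_{1}^{2}\leq\|q\|^{2}\leq Ce^{6\varrho}\|q\|_{1}^{2}.
\end{align*}
These follow from the description of degenerating hyperbolic metrics in \cite{Masur,Wolpert-hyperbolic}. Away from the nodes the metrics converge. On a collar $zw=t$ the metric is comparable with that of the hyperbolic annulus, so the core geodesic has length comparable with $|\log|t||^{-1}$ and the metric is at least $C^{-1}|\log|t||^{-2}|dz/z|^{2}$. Moreover $|\log|t||\leq Ce^{\varrho}$.

\item\label{b4} \textit{On $B$, $\omega_{0}=\theta_{0}+dd^{c}v_{0}$, where $\theta_{0}$ is a smooth form on $\bar{B}$ representing $\kappa_{1}/2$ and $v_{0}$ is bounded.} This is Wolpert's theorem that the Weil-Petersson form is the curvature of a continuous metric on the corresponding line bundle over $\mbar_{g}$; see \cite{Wolpert-line,Wolpert-hyperbolic}.
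\end{enumerate}

\section{Estimates for the vortex equation}\label{vortexsection}
In this section the correspondence between $\cubic$ and $\dproj$ is recalled, and the dependence of the Blaschke metric on the area and the systole is estimated.

\subsection{}
For $q\in\cubic$ there is a unique conformal metric $2e^{\phi}|dz|^{2}$ solving
\begin{align}\label{vortex}
\phi_{z\zb}=e^{\phi}-|q|^{2}e^{-2\phi};
\end{align}
see \cite{Loftin} or section $9$ of \cite{Fox}. Because the linearization of \eqref{vortex} is invertible, $\phi$ depends smoothly on the complex structure and on $|q|^{2}$.

Let $K$ be the canonical bundle. Equip $K\oplus\mathscr{O}\oplus K^{-1}$ with the diagonal metric for which the frame $(dz,1,\partial_{z})$ has squared norms $(e^{-\phi},1,e^{\phi})$, and let $\nabla$ be its Chern connection. Put
\begin{align}\label{higgs}
\vartheta=A\,dz,\qquad A=\begin{pmatrix}0&0&q\\1&0&0\\0&1&0\end{pmatrix}.
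\end{align}
Equation \eqref{vortex} says that $\nabla+\vartheta+\vartheta^{\ast}$ is flat. By \cite{Labourie,Loftin}, its holonomy is that of a convex flat real projective structure having Blaschke metric $2e^{\phi}|dz|^{2}$, and the resulting smooth map $\cubic\to\dproj$ is a $\map$-equivariant bijection. In the terminology of \cite{Fox}, this metric is the distinguished metric of an exact Einstein AH structure with weighted scalar curvature $-2$, and the cubic torsion has squared norm $8|q|^{2}e^{-3\phi}$.

Define $u=\phi-\phi_{0}$, $U=\max u$, and
\begin{align*}
\mm(q)=\tfrac{1}{2}\int|q|^{2}e^{-2\phi}.
\end{align*}
Integrating \eqref{vortex} gives
\begin{align}\label{area}
\int e^{\phi}=2g-2+2\mm.
\end{align}
Hence the area of the Blaschke metric is $4\pi(g-1)+4\pi\mm$.

\subsection{}
The first claim of Lemma \ref{boundlemma} is known; see section $9$ of \cite{Fox}. Its second inequality is Calabi's bound on the curvature of an affine sphere.

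\begin{lemma}\label{boundlemma}
There hold $u\geq0$ and $|q|^{2}\leq e^{3\phi}$. For each $T>0$ there is a constant $C_{T}$, depending only on $T$ and $g$, such that if $\mm(q)\leq T$ then
\begin{align}\label{ubound}
U\leq C_{T}\min\{1+|\log\ell|,\ \ell^{-6}\mm(q)\}.
\end{align}
\end{lemma}

\begin{proof}
It can be supposed that $q\neq0$. Write $|q|_{0}^{2}=|q|^{2}e^{-3\phi_{0}}$. By \eqref{vortex},
\begin{align}\label{uequation}
u_{z\zb}=e^{\phi_{0}}\big(e^{u}-1-|q|_{0}^{2}e^{-2u}\big).
\end{align}
At a minimum of $u$ this gives $u\geq0$, and at a maximum it gives
\begin{align}\label{maxu}
(e^{U}-1)e^{2U}\leq\max|q|_{0}^{2}.
\end{align}
At a maximum of $|q|^{2}e^{-3\phi}$ there holds $0\geq(\log|q|^{2}-3\phi)_{z\zb}=-3\phi_{z\zb}$, so there $|q|^{2}e^{-3\phi}\leq1$.

For $p>0$ the mean value inequality on embedded disks of radius $\ell/2$ gives
\begin{align*}
\max|q|_{0}^{p}\leq C_{p}\ell^{-2}\int|q|_{0}^{p}e^{\phi_{0}}.
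\end{align*}
For $p=2/3$ the integrand is $|q|^{2/3}\leq e^{\phi}$. By \eqref{area} and \eqref{maxu} it follows that
\begin{align*}
e^{U}-1\leq\max|q|_{0}^{2/3}\leq C\ell^{-2}(2g-2+2T).
\end{align*}
Thus $e^{U}\leq C_{T}\ell^{-2}$, which implies the first bound in \eqref{ubound}. For $p=2$ the integral is at most $2e^{2U}\mm$. Hence $U\leq\max|q|_{0}^{2}\leq C\ell^{-2}e^{2U}\mm\leq C_{T}\ell^{-6}\mm$, after enlarging $C_{T}$.
\end{proof}

\subsection{}
Define a smooth function on $\cubic$ by
\begin{align}\label{potential}
F(q)=\int\Big(\tfrac{1}{2}|u_{z}|^{2}+(e^{u}-1-u)e^{\phi_{0}}+\tfrac{1}{2}|q|^{2}e^{-2\phi_{0}-2u}\Big).
\end{align}
Both $F$ and $\mm$ are invariant under $\map$ and under $q\mapsto e^{i\theta}q$.

\begin{lemma}\label{radiallemma}
There hold $\tfrac{d}{d\tau}F(e^{\tau/2}q)=\mm(e^{\tau/2}q)$ and $0\leq F-\mm\leq U\mm$.
\end{lemma}

\begin{proof}
Equation \eqref{uequation} is the Euler-Lagrange equation of \eqref{potential}, regarded as a functional of $u$. So in computing the derivative only the explicit dependence on $q$ matters, and this gives the first claim. Evidently $F\geq\mm$. Multiplying \eqref{uequation} by $u$ and integrating yields
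\begin{align*}
\int\big(|u_{z}|^{2}+u(e^{u}-1)e^{\phi_{0}}\big)=\int u|q|^{2}e^{-2\phi}\leq2U\mm.
\end{align*}
Since $e^{u}-1-u\leq\tfrac{1}{2}u(e^{u}-1)$ for $u\geq0$, the lefthand side is at least $2(F-\mm)$.
\end{proof}

\section{A potential for the Goldman form}\label{potentialsection}
In this section the pullback of $\Omega$ to $\cubic$, also written $\Omega$, is computed.

\subsection{}
Put $Y=\int(e^{\phi}+\tfrac{1}{2}|q|^{2}e^{-2\phi})$, and define a closed $(1,1)$-form on $\cubic$ by
\begin{align}\label{omegadefined}
\omega=dd^{c}Y-\tfrac{1}{2}\pi_{\ast}(dd^{c}\phi)^{2}.
\end{align}
Here $\pi:\mathscr{X}\to\cubic$ is the pullback of the universal curve, and $dd^{c}\phi$ is the first Chern form on $\mathscr{X}$ of the relative canonical bundle with the metric $e^{-\phi}$.

\begin{theorem}\label{goldmantheorem}
There hold $\Omega=-8\pi^{2}\omega$ and $\omega=dd^{c}F-\omega_{0}$.
\end{theorem}

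\begin{proof}
Consider any connection over $\mathscr{X}$ restricting on each fiber to the flat connection of section \ref{vortexsection}, and let $R$ be its curvature. The component of $R$ tangent to the fibers vanishes. The mixed component, evaluated on a vector in the base, is a one-form on the fiber representing the corresponding variation of the flat connection. Comparison with \eqref{goldman} therefore gives
\begin{align}\label{chernweil}
\Omega=-\tfrac{1}{2}\pi_{\ast}\tr(R\wedge R).
\end{align}

Choose a smooth complement in $T^{1,0}\mathscr{X}$ to the vertical subbundle. In local holomorphic coordinates $(z,s^{j})$ it is spanned by vector fields $V_{j}=\partial_{s^{j}}+a_{j}\partial_{z}$. Put $\epsilon=dz-a_{j}ds^{j}$. Extend $\vartheta$ to $\mathscr{X}$ as $A\epsilon$, let $\nabla$ be the Chern connection over $\mathscr{X}$, and apply \eqref{chernweil} to $\nabla+\Psi$, where $\Psi=\vartheta+\vartheta^{\ast}$. The curvature $R_{\nabla}$ of $\nabla$ is diagonal, with entries $(\partial\bar{\partial}\phi,0,-\partial\bar{\partial}\phi)$. The transgression formula reads
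\begin{align*}
\tr(R\wedge R)=\tr(R_{\nabla}\wedge R_{\nabla})+d\tr\big(2\Psi\wedge R_{\nabla}+\Psi\wedge d^{\nabla}\Psi+\tfrac{2}{3}\Psi^{3}\big).
\end{align*}
Since $\Psi$ has vanishing diagonal, $\tr(\Psi\wedge R_{\nabla})=0$. Since $\Psi$ involves only $\epsilon$ and $\bar{\epsilon}$, $\Psi^{3}=0$. Hence
\begin{align}\label{transgressed}
\Omega=4\pi^{2}\pi_{\ast}(dd^{c}\phi)^{2}-\tfrac{1}{2}d\alpha,\qquad\alpha=\pi_{\ast}\tr(\Psi\wedge d^{\nabla}\Psi).
\end{align}

Let $V=V_{j}$. Then $\Psi(V)=\Psi(\bar{V})=0$. Because $A$ is holomorphic and $d\epsilon=-da_{k}\wedge ds^{k}$, the form $\iota(\bar{V})d^{\nabla}\vartheta$ restricts to zero on the fibers. The same is then true of $\iota(V)d^{\nabla}\vartheta^{\ast}$. By the cyclic form of $A$ in \eqref{higgs}, $\tr(\vartheta\wedge d^{\nabla}\vartheta)=0$. Consequently
\begin{align*}
\alpha(\partial_{s^{j}})=-\int_{S}\tr\big(\vartheta^{\ast}\wedge\iota(V)d^{\nabla}\vartheta\big)=-\partial_{s^{j}}\int_{S}\tr(\vartheta^{\ast}\wedge\vartheta)=\partial_{s^{j}}\int_{S}\tr(\vartheta\wedge\vartheta^{\ast}).
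\end{align*}
In the same way, $\alpha(\partial_{\sbar^{j}})=-\partial_{\sbar^{j}}\int_{S}\tr(\vartheta\wedge\vartheta^{\ast})$. On a fiber,
\begin{align*}
\tr(\vartheta\wedge\vartheta^{\ast})=(2e^{\phi}+|q|^{2}e^{-2\phi})\,dz\wedge d\zb,
\end{align*}
and the integral of this is $-4\pi iY$. Thus $\alpha=-4\pi i(\partial-\bar{\partial})Y$ and $d\alpha=16\pi^{2}dd^{c}Y$. In \eqref{transgressed} this proves the first claim.

Since $u$ is a function on $\mathscr{X}$,
\begin{align*}
\tfrac{1}{2}\pi_{\ast}(dd^{c}\phi)^{2}-\omega_{0}=\tfrac{1}{2}dd^{c}\pi_{\ast}\big(u\,(dd^{c}\phi+dd^{c}\phi_{0})\big)=dd^{c}\int\big(ue^{\phi_{0}}-\tfrac{1}{2}|u_{z}|^{2}\big).
\end{align*}
By \eqref{potential}, $F=Y-(2g-2)-\int(ue^{\phi_{0}}-\tfrac{1}{2}|u_{z}|^{2})$, and the second claim follows.
\end{proof}

\section{The horizontal part of the Goldman form}\label{horizontalsection}
In this section it is shown that the horizontal part of $dd^{c}F$ is non-positive, and that it is bounded by a universal multiple of $\mm\,\|v\|_{\infty}^{2}$.

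\subsection{}
Consider a holomorphic disk in $\cubic$, with coordinate $s$ and derivative $w$ at its center. On the family of curves over it choose a smooth lift $V=\partial_{s}+a\partial_{z}$ of $\partial_{s}$. The Beltrami differential $\mu=a_{\zb}$ represents the image of $w$ in $T^{1,0}\teich$. By adding to $V$ a vertical field, $\mu$ can be made to be any given smooth representative on the central fiber. Define
\begin{align}\label{triple}
b=\phi_{s\zb}+a\phi_{z\zb},\qquad\xi=a_{z}+V\phi,\qquad\eta=Vq+a_{z}q-2qV\phi.
\end{align}
On a fiber these are, respectively, a $(0,1)$-form, a function, and a smooth cubic differential. On such triples define a squared Hermitian norm by
\begin{align*}
\N(b,\xi,\eta)=\int\big(|b|^{2}+|\xi|^{2}e^{\phi}+\tfrac{1}{2}|\eta|^{2}e^{-2\phi}\big).
\end{align*}

\begin{lemma}\label{levilemma}
There hold
\begin{gather}
\label{levi}\omega[w]=\N(b,\xi,\eta)-\int|\mu|^{2}\big(e^{\phi}+\tfrac{1}{2}|q|^{2}e^{-2\phi}\big),\\
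\label{constraints}\xi_{\zb}-b=\mu_{z}+\phi_{z}\mu,\qquad\eta_{\zb}+2qb=(\mu q)_{z}-2\phi_{z}\mu q,\\
\label{linearized}b_{z}=\xi e^{\phi}-\eta\bar{q}e^{-2\phi}.
\end{gather}
\end{lemma}

\begin{proof}
Equations \eqref{constraints} result from differentiating \eqref{triple} and using that $q$ is holomorphic in $(z,s)$. The derivative along $V$ of a fiberwise density $W$ is $VW+a_{z}W$. Applying this to both sides of \eqref{vortex} gives \eqref{linearized}.

Let $|f|^{2}e^{\psi}$ be a density with $f$ holomorphic. Put
\begin{align*}
f'=Vf+a_{z}f+fV\psi,\qquad\psi_{V\bar{V}}=\psi_{s\sbar}+a\psi_{z\sbar}+\bar{a}\psi_{s\zb}+|a|^{2}\psi_{z\zb}.
\end{align*}
Then $\partial_{s}\int|f|^{2}e^{\psi}=\int f'\bar{f}e^{\psi}$, and the $\sbar$ derivative of this is $\int(|f'|^{2}+\bar{f}\,\bar{V}f')e^{\psi}$. The function $c=\bar{V}a$ is the coefficient of a globally defined vertical vector field, and $\bar{V}a_{z}=c_{z}-|\mu|^{2}$. Hence
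\begin{align*}
(\bar{V}f')\bar{f}e^{\psi}=(c|f|^{2}e^{\psi})_{z}+(\psi_{V\bar{V}}-|\mu|^{2})|f|^{2}e^{\psi}.
\end{align*}
The first term on the right integrates to zero, so
\begin{align}\label{secondvariation}
\partial_{s}\partial_{\sbar}\int|f|^{2}e^{\psi}=\int\big(|f'|^{2}+(\psi_{V\bar{V}}-|\mu|^{2})|f|^{2}\big)e^{\psi}.
\end{align}
Apply \eqref{secondvariation} with $(f,\psi)=(1,\phi)$, for which $f'=\xi$, and with $(f,\psi)=(q,-2\phi)$, for which $f'=\eta$. By \eqref{vortex}, the terms of $Y_{s\sbar}$ containing $\phi_{V\bar{V}}$ sum to $\int\phi_{V\bar{V}}\phi_{z\zb}$. On the other hand,
\begin{align*}
\big(\tfrac{1}{2}\pi_{\ast}(dd^{c}\phi)^{2}\big)[w]=\int\big(\phi_{s\sbar}\phi_{z\zb}-|\phi_{s\zb}|^{2}\big)=\int\big(\phi_{V\bar{V}}\phi_{z\zb}-|b|^{2}\big).
\end{align*}
Substituting these in \eqref{omegadefined} yields \eqref{levi}.
\end{proof}

\subsection{}
\begin{theorem}\label{horizontaltheorem}
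The form $dd^{c}F$ is positive definite on the fibers of $\cubic\to\teich$. At $q\in\cubic$, for every $v\in T^{1,0}\teich$, there holds
\begin{align}\label{horizontalbound}
-3\,\mm(q)\,\|v\|_{\infty}^{2}\leq(dd^{c}F)^{\hor}[v]\leq0.
\end{align}
\end{theorem}

\begin{proof}
For a disk contained in a fiber take $V=\partial_{s}$, so that $\mu=0$. By \eqref{levi}, $\omega[w]\geq0$, and equality implies $\xi=\eta=0$, hence $q_{s}=0$. Since $dd^{c}F=\omega+\omega_{0}$, this proves the first claim.

Fix a disk in $\teich$ tangent to $v$, and choose $V$ so that $\mu$ is harmonic on the central fiber. The lifts $w$ of $v$ are obtained from the holomorphic sections of $\cubic$ over this disk that pass through $q$. Because $\N\geq0$ and $u\geq0$, it follows from \eqref{levi}, \eqref{wp}, and \eqref{area} that
\begin{align*}
(\omega+\omega_{0})[w]\geq-\|v\|_{\infty}^{2}\int\big(e^{\phi}-e^{\phi_{0}}+\tfrac{1}{2}|q|^{2}e^{-2\phi}\big)=-3\mm\|v\|_{\infty}^{2}.
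\end{align*}
This is the first inequality of \eqref{horizontalbound}.

For the second, let $\T(b,\xi,\eta)=(\xi_{\zb}-b,\ \eta_{\zb}+2qb)$. The kernel of $\T$ comprises the triples
\begin{align}\label{kernel}
(h_{\zb},\ h,\ p-2qh),
\end{align}
where $h$ is a smooth function and $p$ is a cubic holomorphic differential. By \eqref{linearized}, the triple of any lift is $\N$-orthogonal to the elements \eqref{kernel} having $p=0$. The triples of two lifts differ by an element \eqref{kernel} in which $p$ is the difference of the values of $q_{s}$, and every $p$ arises in this way. The last term of \eqref{levi} is the same for all lifts. Hence the triple of the lift minimizing $\omega[w]$ is orthogonal to all of $\ker\T$.

Since $\T$ has surjective symbol, this triple lies in the image of the formal adjoint $\T^{\ast}$. Identify the target of $\T$ with the pairs $(x,y)$, comprising a smooth $(1,0)$ vector field and a smooth quadratic differential, by means of the pairing
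\begin{align*}
\langle(f_{1},f_{2}),(x,y)\rangle=\int\big(f_{1}\bar{x}e^{\phi}+\tfrac{1}{2}f_{2}\bar{y}e^{-2\phi}\big).
\end{align*}
Integration by parts shows that, for some such pair, the minimizing triple is
\begin{align*}
b=\bar{q}ye^{-2\phi}-xe^{\phi},\qquad\xi=-(x_{z}+\phi_{z}x),\qquad\eta=-(y_{z}-2\phi_{z}y).
\end{align*}

Its squared norm $\N$ is now computed in two ways. First, if $|f|^{2}e^{\psi}$ is a function on $S$, there holds the Bochner identity
\begin{align*}
\int|f_{z}+\psi_{z}f|^{2}e^{\psi}=\int\big(|f_{\zb}|^{2}-\psi_{z\zb}|f|^{2}\big)e^{\psi}.
\end{align*}
Apply it to $(x,\phi)$ and to $(y,-2\phi)$. By \eqref{vortex}, the terms without derivatives sum to
\begin{align*}
|\bar{q}ye^{-2\phi}-xe^{\phi}|^{2}+(e^{\phi}-|q|^{2}e^{-2\phi})(|y|^{2}e^{-2\phi}-|x|^{2}e^{\phi})=|qx-y|^{2}e^{-\phi}.
\end{align*}
Hence
\begin{align}\label{norm1}
\N=\int\big(|x_{\zb}|^{2}e^{\phi}+\tfrac{1}{2}|y_{\zb}|^{2}e^{-2\phi}+|qx-y|^{2}e^{-\phi}\big).
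\end{align}
Second, $\N=\langle\T(b,\xi,\eta),(x,y)\rangle$. By \eqref{constraints} and integration by parts this gives
\begin{align}\label{norm2}
\N=-\int\big(\mu\,\overline{x_{\zb}}\,e^{\phi}+\tfrac{1}{2}\mu q\,\overline{y_{\zb}}\,e^{-2\phi}\big).
\end{align}
In \eqref{levi} write $\N$ as twice the real part of \eqref{norm2} minus \eqref{norm1}. There results
\begin{align}\label{horizontalformula}
-\omega^{\hor}[v]=\int\big(|\mu+x_{\zb}|^{2}e^{\phi}+\tfrac{1}{2}|\mu q+y_{\zb}|^{2}e^{-2\phi}+|qx-y|^{2}e^{-\phi}\big).
\end{align}
Because $\phi\geq\phi_{0}$ and $\mu$ is harmonic, the righthand side is at least
\begin{align*}
\int|\mu+x_{\zb}|^{2}e^{\phi_{0}}\geq\int|\mu|^{2}e^{\phi_{0}}=\omega_{0}[v].
\end{align*}
This is the second inequality of \eqref{horizontalbound}.
\end{proof}

In particular, $\omega$ is positive definite on the fibers and negative definite on their orthogonal complement. Hence $(-1)^{n}\omega^{n+r}$ is a positive volume form and, by Theorem \ref{goldmantheorem}, the bijection $\cubic\to\dproj$ is a diffeomorphism.

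\section{Reduction by the circle action}\label{reductionsection}
In this section the volume of $\{\mm\leq T\}$ is shown to be a polynomial in $T$. All the objects considered are invariant under $\Gamma$, and they are regarded as defined over $B$.

\subsection{}
The potential of a K\"ahler quotient is a Legendre transform; see \cite{Burns-Guillemin}. The version needed here is the following.

Let $q\neq0$. By Lemma \ref{radiallemma} and Theorem \ref{horizontaltheorem}, the function $\tau\mapsto\mm(e^{\tau/2}q)$ has positive derivative. It tends to $0$ as $\tau\to-\infty$. It tends to $\infty$ as $\tau\to\infty$, because $2g-2+2\mm\geq\int|q|^{2/3}$ by Lemma \ref{boundlemma} and \eqref{area}. Thus for each $t>0$ the level set $\{\mm=t\}$ is a circle bundle over $\proj(E)$.

Let $\zeta$ be a nowhere vanishing local holomorphic section of the tautological line bundle over $\proj(E)$. Put $G(y,\tau)=F(e^{\tau/2}\zeta(y))$, define $\tau_{t}(y)$ by $G_{\tau}(y,\tau_{t})=t$, and set
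\begin{align}\label{legendre}
w_{t}(y)=t^{-1}G(y,\tau_{t}(y))-\tau_{t}(y)+\log t.
\end{align}
Multiplying $\zeta$ by a holomorphic function $f$ adds $\log|f|^{2}$ to $w_{t}$. Hence $\Theta_{t}=dd^{c}w_{t}$ is a globally defined Chern form of $\mathscr{O}(1)$. In particular, the integral of $\Theta_{t}^{r-1}$ over each fiber of $\proj(E)\to B$ is $1$.

\begin{lemma}\label{reductionlemma}
The forms $\Theta_{t}$ have the following properties.
\begin{enumerate}
\item\label{r1} They extend smoothly to $t=0$, with $\Theta_{0}=dd^{c}\log\|\zeta\|^{2}$.
\item\label{r2} For $t\geq0$, $\Theta_{t}$ is positive definite on the fibers and $-3\|v\|_{\infty}^{2}\leq\Theta_{t}^{\hor}[v]\leq0$.
\item\label{r3} There holds $\partial_{t}\Theta_{t}=dd^{c}f_{t}$ for functions $f_{t}$ on $\proj(E)$ such that, over each point of $B$,
\begin{align*}
\int_{0}^{T}\max|f_{t}|\,dt\leq C_{T}\varrho^{2}.
\end{align*}
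Here the maximum is taken over the fiber, and $C_{T}$ does not depend on the point of $B$.
\item\label{r4} For $T>0$ there holds
\begin{align}\label{coarea}
\int_{\{\mm\leq T\}}\frac{(-1)^{n}\omega^{n+r}}{(n+r)!}=\int_{0}^{T}\int_{\proj(E)}\frac{(-1)^{n}(t\Theta_{t}-\omega_{0})^{n+r-1}}{(n+r-1)!}\,dt.
\end{align}
\end{enumerate}
\end{lemma}

\begin{proof}
The function $G$ is smooth in $y$ and $x=e^{\tau}$ up to $x=0$. By Lemma \ref{radiallemma} it has the form $\tfrac{1}{2}x\|\zeta\|^{2}+O(x^{2})$. By the implicit function theorem the solution of $xG_{x}=t$ is $x=t\hat{x}(y,t)$, where $\hat{x}$ is smooth up to $t=0$ and $\hat{x}(y,0)=2\|\zeta\|^{-2}$. Hence $w_{t}=G/t-\log\hat{x}$ is smooth up to $t=0$, where it equals $\log\|\zeta\|^{2}$ plus a constant. This proves \eqref{r1}.

Parameterize the complement of the zero section of $E$ by $\lambda\zeta(y)$, so that $\tau=\log|\lambda|^{2}$. In the coordinates $(y,\log\lambda)$, the complex Hessian of $F$ has blocks $G_{y\bar{y}}$, $G_{y\tau}$, and $G_{\tau\tau}>0$. Differentiating \eqref{legendre} gives, at $\tau=\tau_{t}$,
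\begin{align}\label{schur}
t\,(w_{t})_{y\bar{y}}=G_{y\bar{y}}-G_{y\tau}G_{\tau\bar{y}}/G_{\tau\tau}.
\end{align}
That is, $t\Theta_{t}$ is the horizontal part of $dd^{c}F$ for the projection to $\proj(E)$, evaluated on $\{\mm=t\}$. Minimizing over lifts in two stages shows that $t\Theta_{t}^{\hor}=(dd^{c}F)^{\hor}$. For $t>0$, \eqref{r2} now follows from Theorem \ref{horizontaltheorem}. For $t=0$ it follows by continuity, since $\Theta_{0}$ restricts to the Fubini-Study form on each fiber.

By \eqref{legendre}, $f_{t}=\partial_{t}w_{t}=(t-F)/t^{2}$, where $F$ is evaluated on $\{\mm=t\}$. By Lemmas \ref{radiallemma} and \ref{boundlemma}, for $t\leq T$,
\begin{align*}
|f_{t}|\leq U/t\leq C_{T}\min\{t^{-1}(1+|\log\ell|),\ \ell^{-6}\}.
\end{align*}
Using the second bound for $t\leq\ell^{6}$ and the first otherwise, the integral over $(0,T)$ is at most a constant, depending on $T$, times $(1+|\log\ell|)^{2}$. With fact \eqref{b3} of section \ref{boundarysection} this proves \eqref{r3}.

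Finally, by \eqref{splitting} and \eqref{schur}, along $\{\mm=t\}$ there holds
\begin{align*}
\omega^{n+r}=(n+r)\,G_{\tau\tau}\,d\tau\wedge\tfrac{1}{2\pi}d\arg\lambda\wedge(t\Theta_{t}-\omega_{0})^{n+r-1}.
\end{align*}
For fixed $y$, $G_{\tau\tau}d\tau=d\mm$. As the integrand of \eqref{coarea} is positive, \eqref{r4} follows from Tonelli's theorem.
\end{proof}

\subsection{}
For $0\leq k\leq n$ and $t\geq0$ define
\begin{align}\label{ikdefined}
I_{k}(t)=(-1)^{k}\int_{\proj(E)}\Theta_{t}^{r-1+k}\wedge\omega_{0}^{n-k}.
\end{align}
By \eqref{r2} of Lemma \ref{reductionlemma}, \eqref{wp}, and fact \eqref{b2} of section \ref{boundarysection}, the forms $\Theta_{t}^{\hor}$ and $\omega_{0}$ are bounded with respect to $\omega_{P}$, uniformly in $t$. Since $\Theta_{t}^{r-1}$ restricts to a probability measure on each fiber, \eqref{splitting} shows that \eqref{ikdefined} converges absolutely.

\begin{lemma}\label{constantlemma}
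The number $I_{k}(t)$ does not depend on $t\geq0$.
\end{lemma}

\begin{proof}
For $k=0$ the integral is $\int_{B}\omega_{0}^{n}$, so suppose $k\geq1$. Let $\chi$ be a smooth function on $\rea$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, and put $\chi_{j}=\chi(\varrho-j)$. This function has compact support in $B$. By fact \eqref{b1} of section \ref{boundarysection}, $dd^{c}\chi_{j}$ is bounded with respect to $\omega_{P}$ uniformly in $j$, and it is supported in $\{\varrho\geq j\}$.

Let $I_{k,j}(t)$ be the integral obtained by inserting the factor $\chi_{j}$ in \eqref{ikdefined}. By \eqref{r3} of Lemma \ref{reductionlemma} and the theorem of Stokes,
\begin{align*}
\frac{d}{dt}I_{k,j}(t)=(-1)^{k}(r-1+k)\int_{\proj(E)}f_{t}\,\Theta_{t}^{r-2+k}\wedge dd^{c}\chi_{j}\wedge\omega_{0}^{n-k}.
\end{align*}
The form $dd^{c}\chi_{j}\wedge\omega_{0}^{n-k}$ is pulled back from $B$, so \eqref{splitting} applies, with $k-1$ in place of $k$. It bounds the righthand side by $C\int_{\{\varrho\geq j\}}\max|f_{t}|\,\omega_{P}^{n}$, with $C$ independent of $t$ and $j$. By \eqref{r1} of Lemma \ref{reductionlemma}, $I_{k,j}$ is continuous at $t=0$. Integrating in $t$ and using \eqref{r3} of that lemma yields
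\begin{align*}
|I_{k,j}(T)-I_{k,j}(0)|\leq C_{T}\int_{\{\varrho\geq j\}}\varrho^{2}\omega_{P}^{n}.
\end{align*}
As $j\to\infty$ the righthand side tends to $0$, while $I_{k,j}(t)\to I_{k}(t)$ by dominated convergence.
\end{proof}

Expanding the integrand of \eqref{coarea} and using Lemma \ref{constantlemma} gives
\begin{align}\label{polynomial}
\int_{\{\mm\leq T\}}\frac{(-1)^{n}\omega^{n+r}}{(n+r)!}=\sum_{k=0}^{n}\frac{T^{r+k}}{(r+k)!\,(n-k)!}\,I_{k}(0).
\end{align}

\section{Segre numbers of the bundle of cubic differentials}\label{segresection}
In this section the numbers $I_{k}(0)$ are evaluated, and Theorem \ref{maintheorem} is proved.

\subsection{}
Two results of V. Guedj and A. Zeriahi, \cite{Guedj-Zeriahi}, are needed. Let $(Z,\theta)$ be a compact K\"ahler manifold of dimension $d$. Let $\mathscr{E}(Z,\theta)$ be the class of $\theta$-plurisubharmonic functions whose non-pluripolar Monge-Amp\`ere measure has total mass $\int_{Z}\theta^{d}$.
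\begin{itemize}
\item If $\psi\leq-1$ is $\theta$-plurisubharmonic, then $-(-\psi)^{1/2}\in\mathscr{E}(Z,\theta)$.
\item A $\theta$-plurisubharmonic function bounded below by a member of $\mathscr{E}(Z,\theta)$ belongs to $\mathscr{E}(Z,\theta)$.
\end{itemize}

\begin{lemma}\label{masslemma}
Let $Z=\proj(\bar{E}^{\ast})$, let $d=\dim Z$, and let $Z^{\circ}$ be the part of $Z$ lying over $B$. For $i=1,2$, let $\theta_{i}$ be a smooth closed real $(1,1)$-form on $Z$, and let $v_{i}$ be a smooth function on $Z^{\circ}$ such that $-C\varrho\leq v_{i}\leq C$ and $\alpha_{i}=\theta_{i}+dd^{c}v_{i}\geq0$. Then for $0\leq p\leq d$,
\begin{align*}
\int_{Z^{\circ}}\alpha_{1}^{p}\wedge\alpha_{2}^{d-p}=\int_{Z}\theta_{1}^{p}\wedge\theta_{2}^{d-p}.
\end{align*}
\end{lemma}

\begin{proof}
Fix a K\"ahler form $\gamma$ on $Z$. For small positive $c_{1}$ and $c_{2}$, the form $\theta=\gamma+c_{1}\theta_{1}+c_{2}\theta_{2}$ is K\"ahler. The function $v=c_{1}v_{1}+c_{2}v_{2}$ is $\theta$-plurisubharmonic on $Z^{\circ}$ and bounded above, so it extends to a $\theta$-plurisubharmonic function on $Z$. For small $\varepsilon>0$, the function $\psi=\varepsilon\log|\sigma|^{2}-1$ is $\theta$-plurisubharmonic. Since $v\geq-C\varrho$, there holds $v\geq-(-\psi)^{1/2}-C'$ for some constant $C'$. Hence $v\in\mathscr{E}(Z,\theta)$. As $v$ is smooth off the pluripolar set $Z\setminus Z^{\circ}$, this means that
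\begin{align*}
\int_{Z^{\circ}}(\gamma+c_{1}\alpha_{1}+c_{2}\alpha_{2})^{d}=\int_{Z}(\gamma+c_{1}\theta_{1}+c_{2}\theta_{2})^{d}.
\end{align*}
The terms in the expansion of the lefthand side are non-negative, so each is finite. Both sides are therefore polynomials in $(c_{1},c_{2})$, and the claim follows by comparing coefficients.
\end{proof}

\begin{lemma}\label{segrelemma}
Let $\hat{s}_{k}$ be the part of degree $k$ of $c(\bar{E}^{\ast})^{-1}$. Then
\begin{align*}
I_{k}(0)=\int_{\bar{B}}\hat{s}_{k}\,(\kappa_{1}/2)^{n-k}.
\end{align*}
\end{lemma}

\begin{proof}
Let $\Theta^{\ast}$ be the Chern form of $\mathscr{O}(1)$ on $\proj(E^{\ast})$ determined by the dual of the $L^{2}$ metric. Let $R$ be the Chern curvature of $E$. At the line spanned by a unit vector $q$, the horizontal part of $\Theta_{0}$ is $-\tfrac{i}{2\pi}\langle Rq,q\rangle$. At the line spanned by $\langle\,\cdot\,,q\rangle$, the horizontal part of $\Theta^{\ast}$ is $+\tfrac{i}{2\pi}\langle Rq,q\rangle$. The map $q\mapsto\langle\,\cdot\,,q\rangle$ preserves the Fubini-Study measures of the fibers. Hence, by \eqref{splitting},
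\begin{align*}
I_{k}(0)=\int_{\proj(E^{\ast})}(\Theta^{\ast})^{r-1+k}\wedge\omega_{0}^{n-k}.
\end{align*}
By \eqref{r2} of Lemma \ref{reductionlemma}, $\Theta^{\ast}\geq0$. By fact \eqref{b3} of section \ref{boundarysection}, $\Theta^{\ast}$ differs from a smooth Chern form of $\mathscr{O}(1)$ on $\proj(\bar{E}^{\ast})$ by $dd^{c}$ of a function lying between $-C\varrho$ and $C$. By fact \eqref{b4}, $\omega_{0}$ also satisfies the hypotheses of Lemma \ref{masslemma}. Thus $I_{k}(0)$ is the intersection number $c_{1}(\mathscr{O}(1))^{r-1+k}(\kappa_{1}/2)^{n-k}$ on $\proj(\bar{E}^{\ast})$. The direct image on $\bar{B}$ of $c_{1}(\mathscr{O}(1))^{r-1+k}$ is $\hat{s}_{k}$.
\end{proof}

\subsection{}
The next lemma is a consequence of D. Mumford's computations in \cite{Mumford}.

\begin{lemma}\label{grrlemma}
The class $\hat{s}_{k}$ is the pullback of the class $s_{k}$ defined by \eqref{segre}, and $\int_{\mbar_{g}}s_{k}\kappa_{1}^{n-k}>0$ for $0\leq k\leq n$.
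\end{lemma}

\begin{proof}
Let $\bar{K}$ be the relative dualizing sheaf of the universal stable curve, let $\psi=c_{1}(\bar{K})$, and let $\Lambda$ be the Hodge bundle. The relative Todd class is $\psi/(e^{\psi}-1)$ plus a class supported on the nodes, and the latter is annihilated by $\psi$. By the Grothendieck-Riemann-Roch theorem,
\begin{align*}
\ch(\pi_{!}\bar{K}^{p+1})-\ch(\pi_{!}\bar{K}^{p})=\pi_{\ast}(\psi e^{p\psi})=\sum_{j\geq0}\frac{p^{j}}{j!}\kappa_{j}.
\end{align*}
Summing over $p=1,2$ gives $\ch_{j}(\bar{E})=\ch_{j}(\Lambda)+(1+2^{j})\kappa_{j}/j!$ for $j\geq1$. For any vector bundle $W$ there holds $c(W^{\ast})^{-1}=\exp\big(\sum_{j\geq1}(j-1)!\ch_{j}(W)\big)$. Together with Mumford's relation $c(\Lambda^{\ast})^{-1}=c(\Lambda)$, this yields \eqref{segre}.

By \eqref{segre}, $s_{k}\kappa_{1}^{n-k}$ is a combination, with positive coefficients, of monomials $\lambda_{i}\kappa_{j_{1}}\cdots\kappa_{j_{p}}$, where $\lambda_{0}=1$. One of these is $\kappa_{1}^{n}$, whose integral is positive because $\kappa_{1}$ is ample. The integral of any such monomial is the intersection number, on the $p$-fold fiber product of the universal curve, of $c_{i}(\Lambda)$ with powers of the pullbacks of $\psi$. Since $\Lambda$ and $\psi$ are nef, it is non-negative by the theorem of W. Fulton and R. Lazarsfeld, \cite{Fulton-Lazarsfeld}.
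\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem \ref{maintheorem}]
By \eqref{area}, the area is at most $4\pi(g-1)+L$ exactly when $\mm\leq L/4\pi$. By Theorem \ref{goldmantheorem}, the volume form of $\Omega$ is $(8\pi^{2})^{n+r}$ times that of $\omega$. Substitute Lemmas \ref{segrelemma} and \ref{grrlemma} in \eqref{polynomial} and divide by the index of $\Gamma$. There results
\begin{align*}
V_{g}(L)=(8\pi^{2})^{n+r}\sum_{k=0}^{n}\frac{(L/4\pi)^{r+k}}{(r+k)!\,(n-k)!}\int_{\mbar_{g}}s_{k}\,(\kappa_{1}/2)^{n-k},
\end{align*}
which is \eqref{mainformula}. The intersection numbers are rational, and they are positive by Lemma \ref{grrlemma}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hilbertcorollary}]
By a theorem of Y. Benoist and D. Hulin, \cite{Benoist-Hulin}, the Hilbert and Blaschke norms on a properly convex plane domain are comparable, with a constant that does not depend on the domain. Hence there is $c>1$ such that the set on which the Hilbert area is at most $A$ lies between the sets on which the Blaschke area is at most $A/c$ and at most $cA$. The claim follows because $V_{g}$ is a polynomial of degree $8g-8$ with positive leading coefficient.
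\end{proof}

\subsection{Example: genus two}
On $\mbar_{2}$ the relevant intersection numbers are (see \cite{Mumford,Faber})
\begin{align*}
&\kappa_{1}^{3}=\tfrac{43}{2880},&&\kappa_{1}\kappa_{2}=\tfrac{1}{240},&&\kappa_{3}=\tfrac{1}{1152},\\
&\lambda_{1}\kappa_{1}^{2}=\tfrac{19}{2880},&&\lambda_{1}\kappa_{2}=\tfrac{1}{480},&&\lambda_{2}\kappa_{1}=\tfrac{7}{5760}.
\end{align*}
By \eqref{segre},
\begin{align*}
s_{1}&=\lambda_{1}+3\kappa_{1},\\
s_{2}&=\lambda_{2}+3\lambda_{1}\kappa_{1}+\tfrac{9}{2}\kappa_{1}^{2}+\tfrac{5}{2}\kappa_{2},\\
s_{3}&=3\lambda_{2}\kappa_{1}+\tfrac{9}{2}\lambda_{1}\kappa_{1}^{2}+\tfrac{5}{2}\lambda_{1}\kappa_{2}+\tfrac{9}{2}\kappa_{1}^{3}+\tfrac{15}{2}\kappa_{1}\kappa_{2}+3\kappa_{3}.
\end{align*}
For $k=0,1,2,3$ the integrals of $s_{k}\kappa_{1}^{3-k}$ are therefore $\tfrac{43}{2880}$, $\tfrac{37}{720}$, $\tfrac{71}{720}$, and $\tfrac{67}{480}$. Substituting these in \eqref{mainformula} gives \eqref{genustwo}.

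\begin{thebibliography}{99}
\bibitem{Benoist-Hulin} Y. Benoist and D. Hulin, \emph{Cubic differentials and finite volume convex projective surfaces}, Geom. Topol. \textbf{17} (2013).
\bibitem{Berndtsson} B. Berndtsson, \emph{Strict and nonstrict positivity of direct image bundles}, Math. Z. \textbf{269} (2011).
\bibitem{Boggi-Pikaart} M. Boggi and M. Pikaart, \emph{Galois covers of moduli of curves}, Compositio Math. \textbf{120} (2000).
\bibitem{Burns-Guillemin} D. Burns and V. Guillemin, \emph{Potential functions and actions of tori on K\"ahler manifolds}, Comm. Anal. Geom. \textbf{12} (2004).
\bibitem{Chen-Moller-Sauvaget} D. Chen, M. M\"oller, and A. Sauvaget, \emph{Masur-Veech volumes and intersection theory: the principal strata of quadratic differentials}, Duke Math. J. \textbf{172} (2023).
\bibitem{Choi-Goldman} S. Choi and W.~M. Goldman, \emph{Convex real projective structures on closed surfaces are closed}, Proc. Amer. Math. Soc. \textbf{118} (1993).
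\bibitem{Choi-Jung} S. Choi and H. Jung, \emph{The volumes of the Hitchin-Riemann moduli spaces are infinite}, preprint.
\bibitem{Collier-Toulisse-Wentworth} B. Collier, J. Toulisse, and R. Wentworth, \emph{Higgs bundles, isomonodromic deformations and minimal surfaces}, preprint.
\bibitem{Duistermaat-Heckman} J.~J. Duistermaat and G.~J. Heckman, \emph{On the variation in the cohomology of the symplectic form of the reduced phase space}, Invent. Math. \textbf{69} (1982).
\bibitem{ElEmam-Sagman} C. El Emam and N. Sagman, \emph{On a Bers theorem for $SL(3,\rea)$}, preprint.
\bibitem{Faber} C. Faber, \emph{Algorithms for computing intersection numbers on moduli spaces of curves, with an application to the class of the locus of Jacobians}, in New Trends in Algebraic Geometry, Cambridge Univ. Press, 1999.
\bibitem{Fox} D.~J.~F. Fox, \emph{Einstein-like geometric structures on surfaces}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{12} (2013).
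\bibitem{Fulton-Lazarsfeld} W. Fulton and R. Lazarsfeld, \emph{Positive polynomials for ample vector bundles}, Ann. of Math. (2) \textbf{118} (1983).
\bibitem{Goldman-symplectic} W.~M. Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. \textbf{54} (1984).
\bibitem{Goldman-convex} W.~M. Goldman, \emph{Convex real projective structures on compact surfaces}, J. Differential Geom. \textbf{31} (1990).
\bibitem{Guedj-Zeriahi} V. Guedj and A. Zeriahi, \emph{The weighted Monge-Amp\`ere energy of quasiplurisubharmonic functions}, J. Funct. Anal. \textbf{250} (2007).
\bibitem{Hitchin} N.~J. Hitchin, \emph{Lie groups and Teichm\"uller space}, Topology \textbf{31} (1992).
\bibitem{Kim-Zhang} I. Kim and G. Zhang, \emph{K\"ahler metric on the space of convex real projective structures on surface}, J. Differential Geom. \textbf{106} (2017).
\bibitem{Labourie} F. Labourie, \emph{Flat projective structures on surfaces and cubic holomorphic differentials}, Pure Appl. Math. Q. \textbf{3} (2007).
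\bibitem{Labourie-McShane} F. Labourie and G. McShane, \emph{Cross ratios and identities for higher Teichm\"uller-Thurston theory}, Duke Math. J. \textbf{149} (2009).
\bibitem{Loftin} J. Loftin, \emph{Affine spheres and convex $\mathbb{RP}^{n}$-manifolds}, Amer. J. Math. \textbf{123} (2001).
\bibitem{Looijenga} E. Looijenga, \emph{Smooth Deligne-Mumford compactifications by means of Prym level structures}, J. Algebraic Geom. \textbf{3} (1994).
\bibitem{Masur} H. Masur, \emph{The extension of the Weil-Petersson metric to the boundary of Teichm\"uller space}, Duke Math. J. \textbf{43} (1976).
\bibitem{Mirzakhani} M. Mirzakhani, \emph{Weil-Petersson volumes and intersection theory on the moduli space of curves}, J. Amer. Math. Soc. \textbf{20} (2007).
\bibitem{Mumford} D. Mumford, \emph{Towards an enumerative geometry of the moduli space of curves}, in Arithmetic and Geometry, vol. II, Birkh\"auser, 1983.
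\bibitem{Rungi-Tamburelli} N. Rungi and A. Tamburelli, \emph{A semi-pseudo-K\"ahler structure on the $SL(3,\rea)$-Hitchin component and the Goldman symplectic form}, Adv. Math. (2025).
\bibitem{Sun} Z. Sun, \emph{Volume of the moduli space of unmarked bounded positive convex $\mathbb{RP}^{2}$ structures}, preprint (2020).
\bibitem{Wang} C.~P. Wang, \emph{Some examples of complete hyperbolic affine $2$-spheres in $\rea^{3}$}, in Global Differential Geometry and Global Analysis, Lecture Notes in Math. 1481, Springer, 1991.
\bibitem{Wolpert-line} S.~A. Wolpert, \emph{On obtaining a positive line bundle from the Weil-Petersson class}, Amer. J. Math. \textbf{107} (1985).
\bibitem{Wolpert-chern} S.~A. Wolpert, \emph{Chern forms and the Riemann tensor for the moduli space of curves}, Invent. Math. \textbf{85} (1986).
\bibitem{Wolpert-hyperbolic} S.~A. Wolpert, \emph{The hyperbolic metric and the geometry of the universal curve}, J. Differential Geom. \textbf{31} (1990).
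\end{thebibliography}
\end{document}
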